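\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Tightness in high dimensions:\\ subcritical surgery and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension three, contact surgery along an isotropic circle takes tight manifolds to tight manifolds. We show that in every odd dimension at least $7$, where this surgery is subcritical, it can take a universally tight manifold to an overtwisted one.

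We also prove that in these dimensions tightness is algorithmically undecidable, even among contact structures in a single almost contact class on a single closed manifold.

Both results come from a family of contact structures indexed by a second homotopy group, whose members are overtwisted precisely when the index vanishes. The family is built from branched covers of Bourgeois manifolds.
\end{abstract}

\tableofcontents

\section{\textbf{Introduction}}

Borman, Eliashberg and Murphy \cite{BEM} divided the contact structures of every dimension into two classes. The \emph{overtwisted} ones are classified by homotopy theory, and the others are called \emph{tight}. Large families of tight structures are now known in high dimensions. Bowden, Gironella and Moreno \cite{BGM} proved that the structures of Bourgeois \cite{Bo} on $V\times\TT^2$ are universally tight in dimension $5$, and Avdek and Zhou \cite{AZ} proved tightness in all dimensions. Applying surgery to such examples, Bowden, Gironella, Moreno and Zhou \cite{BGMZ} found tight non-fillable structures on spheres.

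These proofs establish more than tightness: they produce a filling, or they show that some count of holomorphic curves cannot kill the unit. Much less is known about tightness itself. This paper concerns two basic questions about it: whether it survives surgery, and whether it can be recognized.

Throughout, contact structures are cooriented and contact manifolds have dimension $2n+1$. An isotropic sphere is \emph{framed} if its conformal symplectic normal bundle is trivialized. \emph{Surgery} along a framed isotropic $k$-sphere means attaching a Weinstein handle along it and passing to the new convex boundary. It is \emph{subcritical} if $k<n$. A contact manifold is \emph{universally tight} if its universal cover is tight, in which case it is itself tight.

\medskip

\textbf{Tightness and surgery.} In dimension $3$, surgery preserves tightness. This is due to Colin \cite{Col} for $0$-spheres and to Wand \cite{Wand} for circles. As is pointed out in \cite{BGMZ}, no analogous theorem is available in higher dimensions, and one works instead with the non-vanishing of contact homology, which surgery does preserve. Subcritical surgery is the most favourable case, since it is governed by an $h$-principle. Our first result is that even the subcritical analogue of Wand's theorem is false.

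\begin{thmintro}[Surgery]\label{thm:surgery}
For every $n\geq 3$ there is a closed, connected, universally tight contact manifold of dimension $2n+1$ which becomes overtwisted after surgery along a single framed isotropic circle.
\end{thmintro}

Such a manifold has no weak filling (Lemma \ref{lem:glue}), and its contact homology vanishes by functoriality \cite{Par}.

\medskip

\textbf{Recognizing tightness.} In dimension $3$ tightness has combinatorial characterizations, for instance by right-veering monodromies \cite{HKM}. In high dimensions there are several geometric criteria for overtwistedness \cite{CMP}, and one may hope that one of them can be turned into a decision procedure. This is impossible, and the reason is not the difficulty of recognizing the underlying manifold.

\begin{thmintro}[Undecidability]\label{thm:undecidable}
Let $n\geq3$ and let $G$ be a finitely presented group. There is a closed universally tight contact manifold $Y$ of dimension $2n+1$, with a subgroup $G*\langle x\rangle\leq\pi_1(Y)$, which has the following property. For $w\in G$, let $Y_w$ be the result of surgery along an isotropic circle in the class $xw^{-1}$, with the preferred framing of Section \ref{sec:undecidable}. Then:
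\begin{enumerate}
\item all $Y_w$ are diffeomorphic, by diffeomorphisms which preserve the homotopy class of the almost contact structure;
\item $Y_w$ is overtwisted if $w=1$, and universally tight if $w\neq1$.
\end{enumerate}
\end{thmintro}

By the $h$-principle for subcritical isotropic embeddings, a word representing $w$ is a complete surgery presentation of $Y_w$ over the fixed manifold $Y$. Take for $G$ a group with unsolvable word problem, as given by the Novikov--Boone theorem. Then \emph{no algorithm decides from a surgery presentation whether a contact manifold is tight}, even if the manifold and the almost contact class are fixed in advance.

\medskip

\textbf{A homotopical criterion.} Both theorems follow from a construction in which tightness is equivalent to the non-vanishing of an element of $\pi_2$.

\begin{thmintro}[Criterion]\label{thm:criterion}
For every $n\geq3$ there is a product $T$ of $n-2$ closed surfaces of genus at least $2$ for which the following holds. Let $K$ be a finite connected $2$-complex. There is a closed connected manifold $Y_K$ of dimension $2n+1$, with
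\[
\pi_1(Y_K)=\pi_1(K)\times\pi_1(T),\qquad \pi_2(Y_K)=\pi_2(K),
\]
and a contact structure $\xi_u$ on $Y_K$ for each $u\in\pi_2(K)$, with this property.

Let $c_1,\dots,c_r$, $r\geq0$, be disjoint framed isotropic circles in $(Y_K,\xi_u)$ which represent classes in $\pi_1(K)$. Let $K'$ be obtained from $K$ by attaching $2$-cells along these classes. Then the result of surgery along $c_1,\dots,c_r$ is overtwisted if $u$ becomes zero in $\pi_2(K')$, and universally tight otherwise.
\end{thmintro}

In particular $\xi_u$ is overtwisted if and only if $u=0$. The criterion also separates contact structures whose contact homology is zero.

\begin{corintro}\label{cor:infinite}
For $K=\SSS^1\vee\SSS^2$, the manifold $Y_K$ carries infinitely many pairwise non-contactomorphic universally tight contact structures, each of which becomes overtwisted after surgery along one circle.
\end{corintro}

Our methods do not reach dimension $5$, and they do not decide whether connected sums preserve tightness. We return to both points in Section \ref{sec:questions}.

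\medskip

\textbf{Related work.} The starting point of the construction is Seidel's observation \cite{Sei4} that a squared Dehn twist in dimension $4$ becomes Hamiltonian after a small non-exact deformation. Murphy and Siegel \cite{MS} used this to build Weinstein domains which are not flexible but become flexible after attaching handles. Proposition \ref{prop:five} is the contact coun\-ter\-part of their idea, and we claim no novelty for its mechanism. Open books with left-handed twists were studied in \cite{CDK}.

Branched covers of Bourgeois manifolds were used by Niederkr\"uger and Presas \cite{NP} to produce large neighbourhoods, and their weak fillability was studied by Gironella \cite{Gi}, following \cite{MNW,LMN}. The surgery argument in Section \ref{sec:construction} is that of Bowden, Crowley and Stipsicz \cite{BCS}. Seidel \cite{SeiB} and McLean \cite{McL} encoded group-theoretic problems in symplectic homology to prove undecidability results. Their contact manifolds are Stein fillable, so they are all tight.

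\medskip

\textbf{Outline of the proofs.}

\smallskip
\textsc{The model.} We construct a closed contact manifold $N$ containing an isotropic $2$-sphere $S$. Surgery along $S$ is overtwisted, and yet $N$ has weak fillings which give $S$ any non-zero area. In dimension $5$ this is an explicit open book (Section \ref{sec:weak}). We raise the dimension by passing to branched covers of Bourgeois manifolds (Section \ref{sec:bourgeois}). From dimension $7$ on, $S$ is subcritical.

\smallskip
\textsc{The dichotomy.} We then consider flexible Weinstein cobordisms with concave boundary $N$ (Section \ref{sec:dichotomy}). If $S$ is null-homotopic in the cobordism, the $h$-principle lets us assume that the first handle is attached along $S$, so the convex boundary is overtwisted. If $S$ has infinite order in $\pi_2$, it may still be null-homologous, but its lifts to a suitable infinite cover are not. Every compact part of the convex boundary of this cover then embeds in a weakly fillable manifold. Attaching a $2$-handle changes the cover, and this is how a circle can destroy tightness.

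\section{\textbf{Weak fillings and squared Dehn twists}}\label{sec:weak}

Following \cite{MNW}, a compact symplectic manifold $(W^{2n+2},\omega)$ is a \emph{weak filling} of its boundary $(Y,\ker\alpha)$ if
\[
\alpha\wedge(\omega+t\,d\alpha)^n>0\quad\text{on $Y$ for all } t\geq0 .
\]
We call $[\omega|_Y]\in H^2(Y;\RR)$ the \emph{boundary class} of the filling. We write $OBD(P,\phi)$ for the contact open book with page $P$ and monodromy $\phi$, and $\tau$ for the Dehn--Seidel twist. The disc of radius $R$ is $\DD_R$.

We shall use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item[(a)] \emph{\cite{SSZ}} A weakly fillable contact manifold is tight. (The semi-positive case is in \cite{MNW,BEM}.)
\item[(b)] \emph{\cite[Theorem 1.1]{CMP}} The manifold $OBD(D^*\SSS^n,\tau^{-1})$ is overtwisted.
\item[(c)] \emph{\cite[Theorem 3.2]{CMP}} If $(Y,\ker\alpha)$ is overtwisted, then so is the manifold $(Y\times\DD_R,\ker(\alpha+r^2d\theta))$ for all large $R$.
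\end{enumerate}
\end{theorem}

The next lemma is standard; compare \cite{MNW}.

\begin{lemma}\label{lem:glue}
Let $(E,\lambda)$ be a compact Liouville cobordism. Suppose that $\partial_-E$ has a weak filling $(W,\omega)$ whose boundary class extends over $E$. Then $\partial_+E$ is weakly fillable.
\end{lemma}

\begin{proof}
Put $\alpha=\lambda|_{\partial_-E}$ and $\omega_0=\omega|_{\partial W}$. A collar of $\partial W$ is symplectomorphic to $((-\epsilon,0]\times\partial W,\ \omega_0+d(t\alpha))$. By the definition of a weak filling, this form stays symplectic for all $t\geq0$.

Choose a closed $2$-form $\sigma$ on $E$ which equals $\omega_0$ on a collar of $\partial_-E$ where $\lambda=e^r\alpha$. For large $c$, the form $\sigma+c\,d\lambda$ is symplectic and satisfies the weak filling inequality along $\partial_+E$. On the collar it equals $\omega_0+d(ce^r\alpha)$. It therefore glues to $W\cup([0,c]\times\partial W)$.
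\end{proof}

Every class in $H^2$ extends over a $2$-handle, so surgery along circles preserves weak fillability.

\begin{proposition}\label{prop:five}
Let $N_2=OBD(D^*\SSS^2,\tau^{-2})$, and let $S\subset N_2$ be the zero section of a page, viewed as a Legendrian sphere.
\begin{enumerate}
\item Surgery along $S$ is overtwisted.
\item For every $s\neq0$, the manifold $N_2$ has a weak filling $W_2\cong\SSS^2\times\DD^4$ with $c_1=0$, in which $S$ generates $\pi_2$ and has area $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Surgery along $S$ composes the monodromy with $\tau$ \cite{vK}. So (1) follows from Theorem \ref{thm:known}(b).

For (2), write $T^*\SSS^2=\{(q,p)\in\SSS^2\times\RR^3: q\cdot p=0\}$ and $P=\{|p|\leq1\}$. Let $\lambda$ be the canonical $1$-form and $\sigma$ the pull-back of the area form of $\SSS^2$. Set $\omega_\epsilon=d\lambda+\epsilon\sigma$.

We first recall the construction in \cite[Proposition 1.1]{Sei4}. The action of $SO(3)$ on $(T^*\SSS^2,\omega_\epsilon)$ has a moment map $\mu_\epsilon$, smooth in $\epsilon$, with $|\mu_\epsilon|^2=|p|^2+\epsilon^2$. The Hamiltonian flow of $|\mu_\epsilon|$ rotates each point about the axis $\mu_\epsilon$ with unit angular speed. Choose a function $f$ with $f'=2\pi$ near $0$ and $f=0$ on $[1/2,\infty)$. Let $\phi_\epsilon$ be the time-one map of $\pm f(|\mu_\epsilon|)$. It is the identity wherever $|\mu_\epsilon|$ is small, so it is defined for $\epsilon=0$ too, and it depends smoothly on $\epsilon$. We choose the sign so that $\phi_0=\tau^{-2}$. For $\epsilon\neq0$ the function $f(|\mu_\epsilon|)$ is smooth. Hence $\phi_\epsilon$ is then Hamiltonian, with support in the interior of $P$.

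The form $\omega_\epsilon$ induces a closed $2$-form on the mapping torus of $(P,\phi_\epsilon)$. Identify all these mapping tori with that of $\phi_0$, smoothly in $\epsilon$, preserving the coordinate $\vartheta\in\RR/\ZZ$, and by the identity near the boundary. We obtain closed forms $\Omega_\epsilon$, smooth in $\epsilon$, on a single manifold. Moreover $\Omega_0=d\lambda_0$, where $\lambda_0=\lambda$ near the boundary and on the page $\vartheta=0$.

Choose $g\colon[0,2]\to[0,1]$ with $g=1$ on $[0,1]$, $g'<0$ on $(1,2]$ and $g(2)=0$. For $\epsilon\neq0$ and large $A$, define
\[
W_2=\bigl\{\pi|z|^2\leq A\,g(|p|)+H_\epsilon\bigr\}\subset\bigl(\{|p|\leq2\}\times\CC,\ \omega=\omega_\epsilon+\omega_{std}\bigr),
\]
where $H_\epsilon=\pm f(|\mu_\epsilon|)$. Write $z=|z|e^{2\pi i\vartheta}$. The part of $\partial W_2$ over $P$ is $P\times\RR/\ZZ$, with the form $\omega_\epsilon+dH_\epsilon\wedge d\vartheta$. For the appropriate sign of $H_\epsilon$, its Hamiltonian flow identifies this part with the mapping torus carrying $\Omega_\epsilon$.

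Define a $1$-form on $\partial W_2$ by
\[
\alpha_A=\lambda_0+A\,d\vartheta\quad\text{over } P,\qquad \alpha_A=\lambda+A\,g(|p|)\,d\vartheta\quad\text{over } \{|p|\geq1\}.
\]
The second expression is the restriction of the standard Liouville form of $T^*\SSS^2\times\CC$, whose Liouville field is transverse to this part of the boundary. For large $A$, the form $\alpha_A$ is thus the usual contact form of the open book $N_2$.

We check the weak filling inequality, fixing first a small $\epsilon$ and then a large $A$. Over $P$ we have
\[
\alpha_A\wedge(\omega+t\,d\alpha_A)^2=A\,d\vartheta\wedge(\Omega_\epsilon+t\Omega_0)^2+\lambda_0\wedge(\Omega_\epsilon+t\Omega_0)^2 .
\]
For small $\epsilon$, the first term is at least $cA(1+t)^2$ with $c>0$, and the second is $O((1+t)^2)$. So the sum is positive for large $A$.

Over $\{|p|\geq1\}$ we have $\omega=d\alpha_A+\epsilon\sigma$. A non-zero $5$-form there contains $d\vartheta$ exactly once. After rescaling $z$ by $\sqrt A$, the left-hand side is therefore $A$ times its value for $A=1$, which is
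\[
\alpha_1\wedge\bigl((1+t)\,d\alpha_1+\epsilon\sigma\bigr)^2 .
\]
This is positive for all $t\geq0$ once $\epsilon$ is small, independently of $A$.

Hence $W_2$ is a weak filling. It is diffeomorphic to $D^*\SSS^2\times\DD^2\cong\SSS^2\times\DD^4$, and it has $c_1=0$. The sphere $S$ generates $\pi_2(W_2)$ and has area $4\pi\epsilon$. Both signs of $\epsilon$ are allowed, so rescaling $\omega$ gives every $s\neq0$.
\end{proof}

We let $\rho\colon N_2\subset W_2\to\SSS^2$ be the projection, oriented so that it has degree one on $S$. We let $a\in H^2(N_2;\RR)\cong\RR$ be the class with $a(S)=1$.

\section{\textbf{Branched covers of Bourgeois manifolds}}\label{sec:bourgeois}

The purpose of this section is to carry Proposition \ref{prop:five} to all higher dimensions. Bourgeois manifolds are always tight \cite{BGM,AZ}, but their branched covers retain the overtwistedness of the fibre. The next lemma combines the constructions of \cite{NP} and \cite{Gi}. We include a proof, because we need both of its conclusions for the same contact structure.

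\begin{lemma}\label{lem:product}
Let $(Y^{2m+1},\xi=\ker\alpha)$ be closed and connected, and let $R>0$. There are a closed oriented surface $\Sigma$ of genus at least $2$, a disc $\DD_R\subset\Sigma$ and a contact form $\beta$ on $Y\times\Sigma$ such that:
\begin{enumerate}
\item $\beta=\alpha+r^2d\theta$ on $Y\times\DD_R$;
\item if $(W,\omega)$ is any weak filling of $Y$ and $\omega_\Sigma$ is an area form, then $(W\times\Sigma,\omega+A\omega_\Sigma)$ is a weak filling of $(Y\times\Sigma,\ker\beta)$ for all large $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The structure $\xi$ has a supporting open book \cite{Gir,BHH}. The construction of Bourgeois \cite{Bo} then gives a contact form $\beta$ on $Y\times\TT^2$ which induces $\xi$ on every fibre $Y\times\{q\}$. We orient $\TT^2$ so that $\beta$ is positive.

The $d\beta$-orthogonal complement of $\xi$ in $\ker\beta$ is a connection, and its parallel transport preserves $\xi$ \cite{Ler}. Fix two points of $\TT^2$, and trivialize the bundle near each by parallel transport along rays. Each trivialization differs from the original one by a family of contactomorphisms of $Y$, parametrized by a disc and equal to $\Id$ at the centre. After shrinking the disc, this family extends over $\TT^2$. We pull $\beta$ back by the resulting diffeomorphism and rescale it, so that it restricts to $\alpha$ on every fibre.

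Near each of the two points we now have $\beta=\alpha+H\,d\theta$, where $H/r^2$ is smooth. For a form of this type,
\[
\beta\wedge d\beta^{m+1}=(m+1)\,\partial_rH\ \alpha\wedge d\alpha^m\wedge dr\wedge d\theta .
\]
Thus $\partial_rH>2cr$ for some $c>0$ and all small $r>0$. Replace $H$ by $cr^2+\chi(r)(H-cr^2)$, where $\chi$ increases from $0$ to $1$. The form stays contact, and it now equals $\alpha+cr^2d\theta$ for $r\leq\delta$, for some $\delta>0$.

Let $\Sigma\to\TT^2$ be a $g$-fold cyclic cover, totally branched over the two points. It has genus $g$. Near the branch points we give $\Sigma$ polar coordinates in which the covering is $(r,\theta)\mapsto(r,g\theta)$. The pull-back of $\beta$ there is $\alpha+cg\,r^2d\theta$, so it extends to a smooth contact form on $Y\times\Sigma$. Choosing $g\geq2$ with $cg\delta^2\geq R^2$ and rescaling $r$ gives (1).

For (2), note that $\beta$ restricts to $\alpha$ on each fibre. Hence
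\begin{multline*}
\beta\wedge(\omega+A\omega_\Sigma+t\,d\beta)^{m+1}\\
=\beta\wedge(\omega+t\,d\beta)^{m+1}+(m+1)A\ \alpha\wedge(\omega+t\,d\alpha)^m\wedge\omega_\Sigma .
\end{multline*}
The first term is a polynomial of degree $m+1$ in $t$ with positive leading coefficient. So it is at least $-C(1+t)^m$ for some $C$. The second term is at least $c'A(1+t)^m$ with $c'>0$, because $\omega$ is a weak filling and $\alpha$ is contact. The sum is positive for $A>C/c'$.
\end{proof}

\begin{lemma}\label{lem:stabilize}
Let $\Lambda$ be a framed isotropic sphere in a closed contact manifold $(Y,\ker\alpha)$, and suppose that surgery along $\Lambda$ is overtwisted. Then there is $R>0$ with the following property. If a contact manifold $\widehat Y$ contains $(Y\times\DD_R,\ker(\alpha+r^2d\theta))$ in codimension zero, then surgery on $\widehat Y$ along $\Lambda\times\{0\}$, with the induced framing, is overtwisted.
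\end{lemma}

\begin{proof}
Let $(C,\lambda,\varphi)$ be the elementary Weinstein cobordism given by the handle. Here $\lambda|_{\partial_-C}=\alpha$, and $\varphi\colon C\to[0,1]$ has a single critical point, at a level in $(0,1)$. By Theorem \ref{thm:known}(c), $\partial_+C\times\DD_{R_0}$ is overtwisted for some $R_0$. Put $R=R_0+2$.

Choose a smooth $\chi\colon[0,R]\to[0,1]$ which equals $1$ on $[0,R_0]$, equals $0$ on $[R_0+1,R]$, and has $\chi'<0$ in between. Consider the region
\[
\{\varphi\leq\chi(r)\}\subset(C\times\DD_R,\ \lambda+r^2d\theta).
\]
Attach it along $Y\times\DD_R$ to the top of a compact piece of the symplectization of $\widehat Y$.

The Liouville field is $Z+\frac r2\partial_r$, where $Z$ is that of $C$. The derivative of $\varphi-\chi(r)$ along it is $Z\varphi-\frac r2\chi'(r)$. Both summands are non-negative, and on the hypersurface $\{\varphi=\chi(r)\}$ they do not vanish together. So the field is transverse to the new boundary.

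On the attached region, the field is gradient-like for $\varphi+r^2$ and has a single zero. The stable disc of this zero is the product of the core of the handle with $\{0\}$. We have therefore built an elementary Weinstein cobordism with attaching sphere $\Lambda\times\{0\}$. Its convex boundary is the result of the surgery (see \cite[Chapter 11]{CE}), and it contains $\partial_+C\times\DD_{R_0}$.
\end{proof}

\begin{proposition}[The model]\label{prop:model}
For every $n\geq2$ there are a product $T$ of $n-2$ closed surfaces of genus at least $2$, a contact structure on $N=N_2\times T$, and a framed isotropic sphere in $N$ of the form $S\times\{pt\}$, again denoted by $S$, such that:
\begin{enumerate}
\item surgery along $S$ is overtwisted;
\item for any non-zero real numbers $s_1,\dots,s_l$ there is a class $\kappa\in H^2(T;\RR)$ such that each $s_ia+\kappa$ is the boundary class of a weak filling $W_2\times T$ of $N$, carrying a product symplectic form.
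\end{enumerate}
\end{proposition}

\begin{proof}
The case $n=2$ is Proposition \ref{prop:five}. Given the model for $n$, take $R$ from Lemma \ref{lem:stabilize} and apply Lemma \ref{lem:product}. This gives the model for $n+1$, and (1) holds by the choice of $R$. For (2), choose one constant $A$ which is large enough for all $l$ fillings.
\end{proof}

\section{\textbf{Cobordisms from the model}}\label{sec:dichotomy}

From now on $n\geq3$, and $N$, $S$, $T$ are as in Proposition \ref{prop:model}. The surgery along $S$ is now subcritical.

We recall two facts about a compact cobordism $E$ of dimension $2n+2$. The first is topological \cite{WallG}: if $(E,\partial_+E)$ is $n$-connected, then $E$ is obtained from $\partial_-E$ by attaching handles of index at most $n+1$. The second is the $h$-principle of Cieliebak and Eliashberg.

\begin{theorem}[{\cite[Theorems 13.1 and 14.5]{CE}}]\label{thm:flexible}
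Suppose that $E$ has only handles of index at most $n+1$. Suppose also that it has an almost complex structure extending a given contact structure on $\partial_-E$. Then this formal structure is realized by a flexible Weinstein structure. Any two such realizations are Weinstein homotopic, so their convex boundaries are contactomorphic.
\end{theorem}

Subcritical cobordisms are flexible, and so are concatenations of flexible cobordisms.

\subsection{\textbf{The overtwisted case}}

\begin{proposition}\label{prop:ot}
Let $E$ be a connected flexible Weinstein cobordism with $\partial_-E=N$. If $S$ is null-homotopic in $E$, then $\partial_+E$ is overtwisted.
\end{proposition}

\begin{proof}
Let $E_1$ be the Weinstein cobordism obtained by attaching a $3$-handle to $N$ along $S$. A null-homotopy of $S$ extends the inclusion $N\subset E$ to a map $E_1\to E$. Since $\pi_2U(n+1)=0$, the identification of complex tangent bundles along $N$ extends to a complex bundle map $TE_1\to TE$ over this map.

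By the Smale--Hirsch theorem, the bundle map is homotopic, relative to $N$, to the differential of an immersion. The core of the handle has dimension $3$, and $6<2n+2$. By general position we may therefore take the immersion to be an embedding. So $E=E_1\cup E_2$, and after a homotopy relative to $N$ the almost complex structure of $E$ restricts on $E_1$ to that of the Weinstein handle.

Up to collars, $E_2$ is the complement of a $3$-disc in $E$. Hence the inclusion $E_2\subset E$ is $(2n-2)$-connected. The pair $(E,\partial_+E)$ is $n$-connected because $E$ is Weinstein, and $2n-2\geq n+1$. It follows that $(E_2,\partial_+E)$ is $n$-connected. So $E_2$ is built on $\partial_+E_1$ from handles of index at most $n+1$.

By Proposition \ref{prop:model}, $\partial_+E_1$ is overtwisted. Choose a closed ball in it whose interior contains an overtwisted disc, and isotope all attaching spheres off this ball. In the construction of a flexible structure on $E_2$, each attaching sphere is made isotropic, and loose in the critical index, by a $C^0$-small isotopy. All handles can therefore be attached away from the ball, and the resulting convex boundary is overtwisted.

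This gives a second flexible structure on $E=E_1\cup E_2$, in the same formal class relative to $N$. Theorem \ref{thm:flexible} shows that the original convex boundary is overtwisted too.
\end{proof}

\subsection{\textbf{The tight case}}

\begin{proposition}\label{prop:tight}
Let $E$ be a connected Weinstein cobordism with $\partial_-E=N$. Let $K$ be a finite connected complex, and let $u\colon\SSS^2\to K$ have infinite order in $\pi_2(K)$. Suppose that the map
\[
(u\circ\rho)\times\Id\colon N_2\times T\to K\times T
\]
extends to a map $f\colon E\to K\times T$ which is an isomorphism on $\pi_1$. Then $\partial_+E$ is universally tight.
\end{proposition}

\begin{proof}
Put $Y=\partial_+E$ and $\Gamma=\pi_1(K)$. The cobordism $E$ is obtained from $Y$ by attaching handles of index at least $n+1\geq3$. So $\pi_1(Y)=\Gamma\times\pi_1(T)$. Suppose that the universal cover of $Y$ contains an overtwisted disc $\mathcal D$.

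\medskip
\textbf{Step 1: an intermediate cover.} Only finitely many deck transformations $\gamma$ satisfy $\gamma\mathcal D\cap\mathcal D\neq\emptyset$. The group $\pi_1(T)$ is residually finite, so it has a subgroup of finite index which contains none of these except the identity. Let $T'\to T$ be the corresponding finite cover. Let $\widetilde K$ be the universal cover of $K$, and let $\widetilde E\to E$ be the pull-back under $f$ of $\widetilde K\times T'\to K\times T$.

The disc $\mathcal D$ embeds in $\partial_+\widetilde E$. The concave boundary of $\widetilde E$ is a disjoint union of copies $N_h$ of $N_2\times T'$, indexed by $h\in\Gamma$. The lift of $f$ maps $N_h$ to $\widetilde K\times T'$ by $((h\cdot u)\circ\rho)\times\Id$.

\medskip
\textbf{Step 2: a compact piece.} Present $E$ as a collar of $N$ with finitely many Weinstein handles attached in succession, and lift this presentation. Then $\widetilde E$ is a locally finite union of compact pieces, namely collars of the $N_h$ and lifted handles.

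Take all pieces which meet $\mathcal D$. Add the pieces to which they are attached, then the pieces to which those are attached, and so on. Since $E$ has finitely many handles, this process stops after finitely many steps. The union $E_0$ is a compact Weinstein cobordism, with concave boundary $\bigsqcup_{h\in F}N_h$ for a finite set $F\subset\Gamma$. The omitted handles are disjoint from $\mathcal D$. Hence a neighbourhood of $\mathcal D$ lies in $\partial_+E_0$, and $\partial_+E_0$ is overtwisted.

\medskip
\textbf{Step 3: a weak filling.} The classes $h\cdot u$, for $h\in F$, have infinite order in $\pi_2(K)=H_2(\widetilde K;\ZZ)$. So there is $\sigma\in H^2(\widetilde K;\RR)$ such that $s_h=\sigma(h\cdot u)$ is non-zero for every $h\in F$.

Apply Proposition \ref{prop:model} to the numbers $s_h$, and pass to the cover $T'$. We obtain a class $\kappa\in H^2(T';\RR)$ and, for each $h\in F$, a weak filling of $N_h$ with boundary class $s_ha+\kappa$. These boundary classes are the restrictions of a single class on $E_0$, namely the pull-back of $\sigma+\kappa\in H^2(\widetilde K\times T';\RR)$.

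By Lemma \ref{lem:glue}, $\partial_+E_0$ is weakly fillable. This contradicts Theorem \ref{thm:known}(a).
\end{proof}

\section{\textbf{Proofs of the main theorems}}

\subsection{\textbf{Construction of the structures $\xi_u$}}\label{sec:construction}

Let $K$ be a finite connected $2$-complex. Give $B=K\times T$ a product cell structure, and let $B^{(n)}$ be its $n$-skeleton. Let $\gamma$ be the complex vector bundle $\CC^3\oplus TT$ of rank $n+1$ over $B$, pulled back from $T$.

By \cite{WallT}, there is a compact manifold $X$ of dimension $2n+2$ which is a thickening of $B^{(n)}$ with tangent bundle $\gamma$. Thus $X$ is almost complex, has only handles of index at most $n$, and is simple homotopy equivalent to $B^{(n)}$. We define
\[
Y_K=\partial X .
\]
The inclusion $Y_K\subset X$ is $(n+1)$-connected, so the map $Y_K\to B$ is $n$-connected. Since $n\geq3$ and $T$ is aspherical, $\pi_1(Y_K)$ and $\pi_2(Y_K)$ are as stated in Theorem \ref{thm:criterion}.

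Now fix $u\colon\SSS^2\to K$, and take one of the fillings $W_2\times T$ of $N$. Since $c_1(W_2)=0$, the map
\[
W_2\times T\to\SSS^2\times T\xrightarrow{\ u\times\Id\ }B
\]
is covered by a complex bundle map to $\gamma$. Turn $W_2\times T$ upside down, so that $N$ becomes its incoming boundary. Its disjoint union with $X$ is a cobordism from $N$ to $Y_K$. It comes with a map to $B$ and a stable identification of its tangent bundle with the pull-back of $\gamma$.

Perform surgeries in the interior, along spheres of dimension at most $n$ and compatibly with these data, as in \cite[Section 3]{Kr}. We obtain a connected cobordism $E_u$ from $N$ to $Y_K$ with an $(n+1)$-connected map
\[
f\colon E_u\to B .
\]
The map $Y_K\to B$ is $n$-connected, so the pair $(E_u,Y_K)$ is $n$-connected. Hence $E_u$ has only handles of index at most $n+1$.

These handles have index less than $2n+2$. The stable complex structure of $E_u$ therefore reduces to an almost complex structure which extends the contact structure of $N$. Theorem \ref{thm:flexible} makes $E_u$ a flexible Weinstein cobordism. We let $\xi_u$ be the contact structure on its convex boundary $Y_K$.

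\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Attach Weinstein $2$-handles to $E_u$ along $c_1,\dots,c_r$. The result $E'$ is a flexible cobordism from $N$ to the surgered manifold.

Suppose that $u$ becomes zero in $\pi_2(K')$. Since $f$ is $(n+1)$-connected, the inclusion $K\times\{pt\}\subset B$ lifts up to homotopy to a map $j\colon K\to E_u$. Moreover $f$ is an isomorphism on $\pi_2$ and sends $S$ to $u$, so $S$ is homotopic to $j\circ u$. The attaching loops of the new cells of $K'$ are null-homotopic in $E'$. Hence $j$ extends to a map $K'\to E'$, and $S$ is null-homotopic in $E'$. Proposition \ref{prop:ot} shows that $\partial_+E'$ is overtwisted.

Suppose instead that $u$ is non-zero in $\pi_2(K')$. This group is torsion-free, because it is the second homology of a simply connected $2$-complex. So $u$ has infinite order. The map $f$ extends over the new handles to a map $E'\to K'\times T$, which is an isomorphism on $\pi_1$ by van Kampen's theorem. Proposition \ref{prop:tight} shows that $\partial_+E'$ is universally tight.
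\end{proof}

\subsection{\textbf{Surgery along a circle}}

\begin{proof}[Proof of Theorem \ref{thm:surgery} and Corollary \ref{cor:infinite}]
Let $K=\SSS^1\vee\SSS^2$. Let $x$ generate $\pi_1(K)$ and let $e$ be the class of $\SSS^2$, so that $\pi_2(K)=\ZZ[x^{\pm1}]\,e$. For $j\geq1$ set
\[
u_j=(1-x^j)\,e .
\]
Since $u_j\neq0$, the structure $\xi_{u_j}$ is universally tight.

Attach a $2$-cell along $x^{\pm m}$, where $m\geq1$. The class $e$ then generates a free $\ZZ[\ZZ/m]$-submodule of $\pi_2(K')$. So $u_j$ becomes zero exactly when $m$ divides $j$. By Theorem \ref{thm:criterion}, surgery along a framed isotropic circle in the class $x^{\pm m}$ is overtwisted exactly when $m$ divides $j$. The case $m=1$ proves Theorem \ref{thm:surgery}.

The centre of $\pi_1(Y_K)=\ZZ\times\pi_1(T)$ is generated by $x$. Every diffeomorphism of $Y_K$ therefore preserves $x$ up to inversion. Thus $j$ is an invariant of the contactomorphism type of $\xi_{u_j}$: it is the largest $m$ for which surgery along $x^{\pm m}$ is overtwisted.
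\end{proof}

\subsection{\textbf{Undecidability}}\label{sec:undecidable}

Let $K_G$ be a finite presentation complex of $G$. With $x$ and $e$ as above, set
\[
K=K_G\vee\SSS^1\vee\SSS^2,\qquad u=(1-x)\,e,\qquad Y=(Y_K,\xi_u).
\]
This manifold is universally tight, because $u\neq0$.

Consider an isotropic circle whose class lies in $\pi_1(K)$. Its image in $T$ is null-homotopic, and $\pi_2(T)=0$. So $\gamma$ has a preferred trivialization along it, and this gives a stable trivialization of $\xi_u$. Up to homotopy, there is exactly one framing of the circle for which this trivialization extends over the Weinstein handle. We call it the \emph{preferred framing}.

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
We begin with (2). Attach a $2$-cell to $K$ along $xw^{-1}$. The resulting complex $K'$ has fundamental group $G$, and $e$ generates a free $\ZZ[G]$-submodule of $\pi_2(K')$. The class $u$ becomes $(1-w)e$, which is zero if and only if $w=1$. So (2) follows from Theorem \ref{thm:criterion}.

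For (1), let $\theta_w\colon K\to K$ be a cellular map which is the identity on $K_G\vee\SSS^2$ and sends the loop $x$ to $xw^{-1}$. The map $\theta_w\times\Id$ preserves $B^{(n)}$ and is an isomorphism on $\pi_1$. On the cellular chains of the universal cover, it acts by triangular matrices whose diagonal entries are group elements. It is therefore a simple homotopy equivalence of $B^{(n)}$. Since $\gamma$ is pulled back from $T$, this equivalence is covered by the identity of $\gamma$.

We thus have a simple homotopy equivalence $X\to X$, covered by a complex bundle map. The manifold $X$ has a spine of dimension $n$, and $2n<\dim X$. By the Smale--Hirsch theorem and general position, the bundle map is homotopic to the differential of an embedding of $X$ into its own interior. The complement of this embedding is an $s$-cobordism, hence a product. We obtain a diffeomorphism $\Theta_w$ of $X$ which preserves the almost complex structure up to homotopy. It takes the class $x$ to $xw^{-1}$, and it respects the preferred trivializations.

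Circles in $\partial X$ are determined up to isotopy by their homotopy classes. Let $X_w$ be the almost complex manifold obtained from $X$ by attaching a $2$-handle along $xw^{-1}$, with the preferred framing. Then $\Theta_w$ extends to a diffeomorphism $X_1\to X_w$, which preserves the almost complex structure up to homotopy.

It remains to compare $\xi_u$ with the almost contact structure $\eta$ which $X$ induces on its boundary. By construction, the two are stably homotopic. The map $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected, so they are homotopic outside a ball. Hence $\xi_u$ is homotopic to $\eta\,\#\,\zeta$, where $\zeta$ is an almost contact structure on $\SSS^{2n+1}$ which does not depend on $w$.

We may take the surgery circle disjoint from this ball. As an almost contact manifold, $Y_w$ is then
\[
\partial X_w\,\#\,(\SSS^{2n+1},\zeta)\ \cong\ \partial X_1\,\#\,(\SSS^{2n+1},\zeta).
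\]
This proves (1).
\end{proof}

\begin{remark}
For the preferred framings, the fillings constructed in Proposition \ref{prop:tight} have first Chern class pulled back from the aspherical manifold $T'$. They are therefore semi-positive. So Theorems \ref{thm:surgery} and \ref{thm:undecidable} need only the semi-positive case of Theorem \ref{thm:known}(a).
\end{remark}

\section{\textbf{Further discussion and open questions}}\label{sec:questions}

Our arguments need a surgery which kills an element of $\pi_2$. A connected sum never does this, since it admits a collapse map onto each summand. So the analogue of Colin's theorem is untouched.

\begin{question}
Is the connected sum of two tight contact manifolds of dimension at least $5$ always tight?
\end{question}

Proposition \ref{prop:tight} remains valid in dimension $5$. The proof of Proposition \ref{prop:ot} does not, because $S$ is then Legendrian and the handle attached along it need not be flexible. The following is what is missing to extend our results to that dimension.

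\begin{question}
Is surgery on $OBD(D^*\SSS^2,\tau^{-2})$ along a loose Legendrian sphere homotopic to $S$ overtwisted?
\end{question}

Finally, the undecidability in Theorem \ref{thm:undecidable} comes from the action of $\pi_1$ on $\pi_2$. The problems shown to be undecidable in \cite{SeiB,McL} concern simply connected manifolds.

\begin{question}
Is tightness undecidable for contact structures on $\SSS^{2n+1}$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AZ} R. Avdek and Z. Zhou, \emph{Bourgeois' contact manifolds are tight}, preprint (2024).

\bibitem{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{Bo} F. Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002).

\bibitem{BCS} J. Bowden, D. Crowley and A. Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. 109 (2014).

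\bibitem{BGM} J. Bowden, F. Gironella and A. Moreno, \emph{Bourgeois contact structures: tightness, fillability and applications}, Invent. Math. 230 (2022).

\bibitem{BGMZ} J. Bowden, F. Gironella, A. Moreno and Z. Zhou, \emph{Tight contact structures without symplectic fillings are everywhere}, arXiv:2211.03680.

\bibitem{BHH} J. Breen, K. Honda and Y. Huang, \emph{The Giroux correspondence in arbitrary dimensions}, preprint (2023).

\bibitem{CMP} R. Casals, E. Murphy and F. Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

\bibitem{CDK} R. Chiang, F. Ding and O. van Koert, \emph{Non-fillable invariant contact structures on principal circle bundles and left-handed twists}, Internat. J. Math. 27 (2016).

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59 (2012).

\bibitem{Col} V. Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris 324 (1997).

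\bibitem{Gi} F. Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. 376 (2020).

\bibitem{Gir} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing, Vol. II (2002).

\bibitem{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem{vK} O. van Koert, \emph{Lecture notes on stabilization of contact open books}, M\"unster J. Math. 10 (2017).

\bibitem{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).

\bibitem{Ler} E. Lerman, \emph{Contact fiber bundles}, J. Geom. Phys. 49 (2004).

\bibitem{LMN} S. Lisi, A. Marinkovi\'c and K. Niederkr\"uger, \emph{On properties of Bourgeois contact structures}, Algebr. Geom. Topol. 19 (2019).

\bibitem{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).

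\bibitem{McL} M. McLean, \emph{Computability and the growth rate of symplectic homology}, preprint (2011).

\bibitem{MS} E. Murphy and K. Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. 22 (2018).

\bibitem{NP} K. Niederkr\"uger and F. Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. 14 (2010).

\bibitem{Par} J. Pardon, \emph{Contact homology and virtual fundamental cycles}, J. Amer. Math. Soc. 32 (2019).

\bibitem{SSZ} W. Schmaltz, S. Suhr and K. Zehmisch, \emph{Non-fillability of overtwisted contact manifolds via polyfolds} (2025).

\bibitem{Sei4} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, in: Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938 (2008).

\bibitem{SeiB} P. Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006.

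\bibitem{WallT} C. T. C. Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5 (1966).

\bibitem{WallG} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. 3 (1971).

\bibitem{Wand} A. Wand, \emph{Tightness is preserved by Legendrian surgery}, Ann. of Math. 182 (2015).

\end{thebibliography}

\end{document}
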